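# Free boundary regularity for the elliptic–parabolic problem and for tumor growth with active motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop a regularity theory for the free boundary of $\partial_tu^+-\Delta u=f(u)$ in every dimension $n\ge2$. We show that flat free boundaries are smooth in space, and we bound the dimension of the singular set. For the Hele-Shaw tumor model with active motion, a growing planar tumor is a $C^\infty$ classical solution on an open set of times of full measure. The cell density has modulus of continuity $1/\log\log(1/r)$, and this is optimal for $n\ge3$.

## 1. Introduction

Kim, Perthame and Souganidis [KPS] studied
$$\partial_t\rho_m-\Delta\rho_m^m-\nu\Delta\rho_m=\rho_mG(p_m),\qquad p_m=\tfrac m{m-1}\rho_m^{m-1},\tag{1.1}$$
where $\nu>0$, $G$ is smooth, $G'<0$, and $G(p_M)=0$ for some $p_M>0$. The domain $\Omega$ is $\mathbb R^n$, or a bounded domain with boundary value $\rho_L<1$. The initial pressures are bounded. The initial densities converge uniformly to a continuous integrable $\rho_0$, and $\{\rho_0=1\}$ is the closure of a bounded Lipschitz domain.

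They proved that $\rho_m\to\rho$ uniformly and $u_m=\nu(1-\rho_m)-\rho_m^m\to u$ a.e. Here $u^+=\nu(1-\rho)$, and $u^-=p\le p_M$ is the pressure. On bounded time intervals, $\{\rho=1\}$ stays in a compact subset of $\Omega$. After rescaling time by $\nu$, the limit solves
$$\partial_tu^+-\Delta u=f(u)\tag{E}$$
with $f(s)=(s^+/\nu-1)G(s^-)$. We call these limits *tumor solutions*. With $f=0$, (E) is the model equation for flow in a partially saturated porous medium.

### Previous results

The interface is well understood when $n=1$ [DP, BH, KS2]. For bounded data it is $C^{1/2}$ in time, and this is optimal [KS2].

For $n\ge2$, the known results include well-posedness [AL, O], continuity of $u^+$ [DG], Lipschitz interfaces for certain globally monotone flows [HW], and short-time classical solutions [BD]. For growing tumors, $u\in L^2_tH^2_x$ [PQTV].

Kriventsov and Soria-Carro proved that flat interfaces are smooth when *both* phases are uniformly parabolic [KS1]. For the elliptic–parabolic problem they note that "there are no genuinely local results in the literature concerning the smoothness of the free boundary". They leave open the higher-dimensional problem, including its generic behavior [KS2].

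For $\nu=0$ the regularity theory rests on the obstacle problem; see [FRS, CKM]. That reduction is not available here. A further difficulty is that a distant topological change can make $u$ jump in time throughout a component of the elliptic phase.

### New results

Throughout, $n\ge2$ and $f$ is continuous on $\mathbb R$ and smooth on $(-\infty,0]$ and on $[0,\infty)$. A *solution* is a locally bounded distributional solution of (E) with $\nabla u\in L^2_{\rm loc}$.

For $z=(x,t)$, put $Q_r^-(z)=B_r(x)\times(t-r^2,t)$ and $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$. We use the parabolic distance $d(z,z')=\max(|x-x'|,|t-t'|^{1/2})$, with Hausdorff measures $\mathcal P^s$ and dimension $\dim_p$. A smoothly moving hypersurface has $\dim_p=n+1$. The time slices $F_t$ of any set $F$ satisfy
$$\int^*\mathcal H^{s-2}(F_t)\,dt\le C\,\mathcal P^s(F)\qquad(s\ge2).\tag{1.2}$$

**Theorem A (flat implies smooth).** *There is $\varepsilon_*(n)>0$ with the following property. Let $u$ be a solution in $Q_1^-$ such that, for some $\varepsilon\le\varepsilon_*$,*
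$$\|u-x_n\|_{L^\infty(Q_1^-)}+\|f\|_{C^{n+4}[-2,0]}+\|f\|_{C^{n+4}[0,2]}\le\varepsilon .$$
*Then there is a continuous $g(x',t)$ such that, a.e. in $Q^-_{1/2}$, $u$ has the sign of $x_n-g$ and $|\nabla u-e_n|\le C(n)\varepsilon$. All $x'$-derivatives of $g$ are bounded, and $|g(x',t)-g(x',s)|\le C(n)\varepsilon|t-s|^{1/2}$.*

Theorem A assumes no monotonicity and no time regularity.

If $\partial_tu$ is locally bounded above, then $u$ has a canonical representative and the free boundary $\Gamma=\{u=0\}$ is closed (§3). Let $\mathcal R$ be the relatively open set of points of $\Gamma$ around which Theorem A applies after rescaling, and let $\Sigma=\Gamma\setminus\mathcal R$. If $f(0)=-c<0$, set
$$\operatorname{dev}(z_0,r)=\frac1{cr^2}\inf_{|e|=1}\Big\|u-\frac c2\big(e\cdot(x-x_0)\big)^2\Big\|_{L^\infty(Q_r(z_0))}.$$
Let $\Sigma_{\rm thin}$ be the set of $z_0\in\Sigma$ with $\liminf_{r\to0}\operatorname{dev}(z_0,r)=0$. At these points $\{u\le0\}$ has zero lower density.

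**Theorem B (partial regularity).** *If $f(0)<0$ and $\partial_tu$ is locally bounded above, then*
$$\dim_p(\Sigma\setminus\Sigma_{\rm thin})\le n,\qquad \dim_p\Sigma\le n+1 .$$
*Hence, for a.e. $t$, $\Gamma_t$ has dimension at most $n-1$, and it is a $C^\infty$ hypersurface away from the thin points and a set of dimension at most $n-2$.*

Both bounds are attained. For $f=-1$, take $u=x_1^2-x_2^2/2$ and $u=x_n^2/2$.

**Theorem C (monotone solutions).** *Let $f$ be arbitrary, and suppose that locally $\partial_tu\le-c_0<0$. Then $\mathcal H^{n-2}(\Sigma_t)=0$ for a.e. $t$.*

**Theorem D (the tumor model).** *Let $u$ be a tumor solution.*

1. *For $t>0$, $\partial_tu$ is locally bounded above. So Theorem B applies for all initial data allowed in [KPS].*
2. *Suppose the tumor is growing, meaning that $\partial_tu\le0$ and $u$ is not stationary on any time interval. Then $\mathcal H^{n-2}(\Sigma_t)=0$ for a.e. $t$. If $n=2$, there is an open set of times of full measure on which $\Gamma$ is $C^\infty$ in space and time, and $\rho,p$ are $C^\infty$ up to $\Gamma$ from each side.*
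3. *On compact subsets of $\Omega\times(0,\infty)$, $|\rho(z)-\rho(z')|\le C/\log\log(1/d(z,z'))$ when $d(z,z')$ is small.*

*For every $n\ge3$ there are a radial tumor solution and a time $t_0>0$ such that $\rho(0,t_0)=1$ and*
$$\limsup_{\tau\downarrow0}\ \big(1-\rho(0,t_0-\tau)\big)\log\log(1/\tau)>0 .$$
*In particular, the density need not be Hölder continuous.*

Monotonicity in time is the standing assumption of [PQTV], where the limit model was derived. We do not prove smoothness at almost every time for $n\ge3$.

For Theorem A, we approximate $u$ by exact regular solutions on thinner and thinner slabs around the interface. The error decays faster than any power of the width. For Theorems B and C, the volume swept by the interface replaces a monotonicity formula.

## 2. Proof of Theorem A

In this section constants depend only on $n$ unless indicated, and $\delta=\delta(n)$ is small.

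We use Otto's local contraction inequality [O]. If $w$ and $u$ are solutions and $f$ has Lipschitz constant $L$ on their range, then
$$\partial_t(w^+-u^+)^+-\Delta(w-u)^+\le L(w-u)^+ .\tag{2.1}$$
The source causes no difficulty in Otto's argument. Test the equations for $w(t)$ and $u(s)$ with $\min\{1,(w(t)-u(s))^+/\eta\}\psi(x,t,s)$, where $\psi\ge0$, and use the chain rule of [AL]. Subtract, discard the nonnegative term containing $|\nabla w(t)-\nabla u(s)|^2$, and let $\eta\to0$. Finally concentrate $\psi$ on $\{s=t\}$.

### 2.1. Slab solutions

We use the hodograph transform, as [KS2] did for $n=1$. For $\theta\le1$ let
$$S_\theta=(\mathbb R/2\pi\mathbb Z)^{n-1}\times(-\theta,\theta)\times(-\infty,0),$$
with variables $(x',y,t)$. Put $\chi=1_{\{y>0\}}$ and $\mathcal A(p)=\big(p',-(1+|p'|^2)/p_n\big)$, and consider
$$\chi H_t=\operatorname{div}\mathcal A(\nabla H)-f(y)H_y .\tag{2.2}$$
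For $H=y+h$ this reads
$$\chi h_t-\Delta h=\partial_y\mathcal N(h),\qquad \mathcal N(h)=-\frac{|\nabla h|^2}{1+h_y}-\int_0^yf(s)(1+h_y)\,ds .$$
A *slab solution* is a bounded distributional solution in $S_\theta$ with $|\nabla h|\le\delta$. Its interface is $g=H|_{y=0}$. Testing against bump functions supported in $\{y>0\}$ shows that $H$ is continuous on $\{y\ge0\}$ and that
$$|g(x',t)-g(x',s)|\le C(\|\nabla h\|_\infty+\varepsilon)|t-s|^{1/2}\qquad(|t-s|\le\theta^2).\tag{2.3}$$

Define the inverse $w$ by $w(x',H(x',y,t),t)=y$. It solves (E) in $\{|x_n-g|<3\theta/4\}$. To see this, let $\varphi$ be a test function on that set. Put $\psi=\varphi(x',H,t)$ and $\Phi=-\int_{x_n}^\infty\varphi$. Then $\mathcal A(\nabla H)\cdot\nabla\psi=-H_y\nabla w\cdot\nabla\varphi$. Mollifying $H$ in time gives
$$\langle\chi H_t,\psi\rangle=-\int\chi\,\Phi_t(x',H,t)\,dx'dy\,dt=\int w^+\varphi_t\,dx\,dt .$$
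These two identities turn (2.2) into (E). Likewise, $w$ solves the parabolic equation classically where $0<w<\theta$. For a.e. $t$ it solves the elliptic equation classically where $-\theta<w<0$.

For functions of $(y,t)$ define
$$|F|_\theta=\|F\|_\infty+\operatorname*{ess\,sup}_t\ \sup_{0<\bar y<y\le\theta}\frac{|F(y,t)-F(\bar y,t)|}{((y-\bar y)/y)^{1/2}} .$$
For functions on $S_\theta$ with Fourier coefficients $F_k(y,t)$ in $x'$, define
$$\|F\|_\theta=\sum_{k\in\mathbb Z^{n-1}}(1+\sigma|k|)^N|F_k|_\theta .$$
For all $\sigma\in[0,1]$ and $N\ge0$ this is a Banach algebra norm, and it does not increase under restriction to a thinner slab. **The constants in Lemmas 1 and 2 do not depend on $\theta,\sigma,N$.**

**Lemma 1.** *There is a linear map $F\mapsto h=\mathcal SF$ such that $\chi h_t-\Delta h=\partial_yF$ in $S_\theta$, $h=0$ on $\{y=\pm\theta\}$, and $\|\nabla h\|_\theta\le C\|F\|_\theta$.*

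*Proof.* Treat each Fourier mode separately and rescale to $\theta=1$. Given $\lambda\ge0$ and $|F|_1\le1$, we must solve
$$\chi h_t-h_{yy}+\lambda^2h=F_y,\qquad h(\pm1,t)=0,$$
with $|h_y|_1+\lambda|h|_1\le C$. We may assume that $F$ is real.

*The side $y<0$.* For each $t$, let $h_0$ solve the ODE with zero values at $-1$ and $0$. The flux $\phi=\partial_yh_0+F$ satisfies $\phi'=\lambda^2h_0$ and $-\phi''+\lambda^2\phi=\lambda^2F$, with Neumann conditions. If $\lambda=0$, it equals the mean of $F$. Hence $|\phi|\le1$, and interpolation gives $|\partial_yh_0|+\lambda|h_0|\le C$. We set
$$h=h_0+h(0,t)\,\frac{\sinh\lambda(1+y)}{\sinh\lambda}.$$
The flux at $y=0$ is then $b(t)+\kappa h(0,t)$, where $|b|\le1$ and $\kappa=\lambda\coth\lambda\asymp1+\lambda$.

*The side $y>0$.* Write $h=h_1+h_2$. Extend $F|_{(0,1)}$ to a function $\tilde F$ on $\mathbb R$ that is odd about $0$ and even about $1$. With $P_\tau$ the heat semigroup, let
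$$h_1=\int_0^\infty e^{-\lambda^2\tau}\,\partial_yP_\tau\tilde F(\cdot,t-\tau)\,d\tau .$$
This solves the equation, vanishes at $1$, and has zero flux at $0$. Since $\tilde F$ is $4$-periodic with mean zero, $|\partial_yP_\tau\tilde F|\le C\tau^{-1/2}e^{-\tau}$. So $\kappa|h_1|\le C$.

For $y\in(0,1]$ and all real $\bar y$ we have $|\tilde F(\bar y)-\tilde F(y)|\le C(|\bar y-y|/y)^{1/2}$. Therefore
$$|\partial_y^jP_\tau\tilde F(y)|\le C\tau^{1/4-j/2}y^{-1/2}\qquad(j=1,2,3).$$
Oddness also gives $|\partial_y^2P_\tau\tilde F(y)|\le Cy\tau^{-3/2}$. Splitting the integral at $\tau=y^2$ yields $|\partial_yh_1|\le C$.

For $y/2\le\bar y<y$, the increments of $\partial_yh_1$ and of $\lambda h_1$ are at most
$$C\int_0^\infty\min\{1,(y-\bar y)\tau^{-1/2}\}\,\tau^{-3/4}y^{-1/2}d\tau\le C\big((y-\bar y)/y\big)^{1/2}.$$
For $\lambda h_1$ we used $\lambda e^{-\lambda^2\tau}\le\tau^{-1/2}$.

Let $h_2$ be the bounded weak solution of the homogeneous equation with $h_2(1,t)=0$ and
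$$\partial_yh_2-\kappa h_2=b+\kappa h_1\quad\text{at }y=0 .$$
It is unique by energy decay. The maximum principle gives $\kappa|h_2|\le C$. The derivative $\partial_yh_2$ solves the same equation, is bounded at $0$, and satisfies a Neumann condition at $1$. So $|\partial_yh_2|\le C$. These bounds hold first for smooth data vanishing at early times, and then for bounded data by a weak limit.

Reflect across $y=1$ and apply interior estimates to $e^{\lambda^2t}h_2$ on backward cylinders. This gives $|\partial_y^2h_2|+\lambda|\partial_yh_2|\le C/y$, and hence the Hölder bounds. The values and the fluxes of $h$ match at $y=0$. ∎

For a function $\phi$ on $S_\theta$ put $[\phi]=\|\nabla\phi\|_\theta+\theta\|\chi\phi_t-\Delta'\phi\|_\theta$, where $\Delta'$ is the Laplacian in $x'$.

**Lemma 2.** *Let $H=y+h$ be a slab solution, let $\phi$ be bounded, and let $\|\nabla h\|_\theta$, $[\phi]$, $\varepsilon$ be small. There is a slab solution $H\oplus\phi=H+\phi+v$ with $v=0$ on $\{y=\pm\theta\}$ and*
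$$\|\nabla v\|_\theta\le C[\phi],\qquad|v|\le C\theta[\phi].$$
*There is also a slab solution with $\|\nabla h\|_\theta+\|h\|_\infty\le C\varepsilon$.*

*Proof.* We have $|\int_0^yF|_\theta\le2\theta\|F\|_\infty$. By the algebra property, $\nabla h\mapsto\mathcal N(h)$ has Lipschitz constant $C(\delta+\varepsilon)$ on the ball of radius $\delta$. So the Picard iteration for
$$v=\mathcal S\Big(\mathcal N(h+\phi+v)-\mathcal N(h)+\phi_y-\int_0^y(\chi\phi_t-\Delta'\phi)\Big),$$
started at $0$, converges with the stated bounds. For the last claim, iterate $h=\mathcal S\mathcal N(h)$. The iterates do not depend on $\sigma$ or $N$. ∎

### 2.2. The iteration

Take $\sigma=0$ until Step 3. Set
$$\theta_j=2^{-j}\theta_0,\quad d_j=\theta_j^{1/(4n+4)},\quad r_0=\tfrac34,\quad r_{j+1}=r_j-(4n+10)d_{j+1},$$
where $\theta_0(n)$ is small. In particular $\inf r_j>1/2$. Write $D_r=B'_r\times(-r^2,0)$. Let $e_0=C\varepsilon$ and $e_{j+1}=\theta_{j+1}e_j$. Then
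$$\sum_j\theta_j^{-K}e_j\le C_K\varepsilon\qquad\text{for every }K.\tag{2.4}$$
All smallness conditions below follow from (2.4) once $\varepsilon_*$ is small.

We construct slab solutions $H_j=y+h_j$ on $S_{\theta_j}$, with interfaces $g_j$ and inverses $w_j$, such that $\|\nabla h_j\|_{\theta_j}\le C\varepsilon$ and
$$|u-w_j|\le e_j\quad\text{for }(x',t)\in D_{r_j},\ |x_n-g_j|<\tfrac34\theta_j .\tag{2.5}$$
The last claim of Lemma 2 provides $H_0$. Suppose $H_j$ is given, and write $\theta=\theta_{j+1}$ and $d=d_{j+1}$. Statements on the elliptic side are meant for a.e. $t$.

**Step 1: match two level sets of $u$.** By (2.5), $u$ and $w_j$ have the same strict sign where $\theta_j/8<|x_n-g_j|<3\theta_j/4$. By (2.3), interior estimates at scale $\theta$ apply to the semilinear equation and to the linear equation for $u-w_j$. On the layers
$$\Lambda_j=\{\theta_j/4\le|x_n-g_j|\le5\theta_j/8,\ (x',t)\in D_{r_j-d}\}$$
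they give
$$|D_x^kw_j|\le C_k\theta^{1-k},\qquad|D_x^k(u-w_j)|\le C_k\theta^{-k}e_j .\tag{2.6}$$
On the positive side the same holds with time derivatives, each counting as two space derivatives. For $k\le n+3$ the constants are dimensional. For larger $k$ they may also depend on $f$.

Thus $\partial_nu>1/2$ in $\Lambda_j$. The level sets $\{u=\pm\theta\}$ in $\Lambda_j$ are graphs $x_n=H_j(x',\pm\theta,t)+\phi_\pm(x',t)$, with
$$|D^k_{x'}\phi_\pm|+\theta^2|D_{x'}^k\partial_t\phi_+|\le C_k\theta^{-k}e_j .$$
Let $\xi(x',t)$ be a cutoff equal to $1$ on $D_{r_j-2d}$ and to $0$ outside $D_{r_j-d}$. Define
$$\phi_j=\xi\,(y^+\phi_++y^-\phi_-)/\theta,\qquad H_{j+1}=H_j|_{S_\theta}\oplus\phi_j .$$
The weighted sum of Fourier coefficients is controlled by the $C^{N+n}_{x'}$ norm. Hence, for any weight,
$$[\phi_j]\le C_N\theta^{-N-n-1}e_j,\tag{2.7}$$
where we may take $N=0$ if $\sigma=0$. By (2.4) these increments are summable, so $\|\nabla h_{j+1}\|_\theta\le C\varepsilon$ with $C$ independent of $j$.

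Let $\mathcal W=\{H_{j+1}(x',-\theta,t)<x_n<H_{j+1}(x',\theta,t)\}$. Over $D_{r_j-2d}$ we have $u=w_{j+1}$ on the top and bottom of $\mathcal W$. Inside $\mathcal W$,
$$|u-w_{j+1}|\le C\theta^{-n}e_j\le\theta^{-n-1}e_j .$$

**Step 2: the error decays away from the lateral boundary.** Suppose that $|u-w_{j+1}|\le\eta$ in $\mathcal W$ over $D_r$, where $r\le r_j-2d$ and $\eta\le\theta^{-n-1}e_j$. We claim that the bound improves to $\theta^{1/2}\eta$ over $D_{r-2d}$.

Choose $\omega(x',t)\in[0,1]$ equal to $0$ on $D_{r-2d}$ and to $1$ outside $D_{r-d}$, with $[\omega]\le Cd^{-n-1}$. Let $\hat H=H_{j+1}\oplus(4\eta\omega)$, with inverse $\hat w$. By Lemma 2,
$$|\hat H-H_{j+1}-4\eta\omega|\le C\theta^{3/4}\eta .\tag{2.8}$$
Consider the intersection of $\mathcal W$ with the domain of $\hat w$, over $D_r$.

- On its top, $u=\theta\ge\hat w$.
- On its bottom, $\hat w=-\theta\le u$, because $\partial_nu>0$ in $\Lambda_j$.
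- Where $\omega=1$, (2.8) gives $\hat w\le w_{j+1}-\eta\le u$.

Extend $m=(\hat w-u)^+$ and $m_1=(\hat w^+-u^+)^+$ by zero. Then $\partial_tm_1-\Delta m\le\varepsilon m$ in $\mathbb R^n\times(-\infty,0)$. Near the interface this is (2.1). Near the top and bottom it is the usual extension by zero of a nonnegative subsolution that vanishes on the boundary.

The support of $m$ is bounded and lies in $\{|x_n|<1\}$. Test with $\cos x_n$ times a nonincreasing time cutoff. Since $\varepsilon<1$, we get $m=0$. By (2.8), $u\ge w_{j+1}-C\theta^{3/4}\eta$ over $D_{r-2d}$. The same argument with $-4\eta\omega$ gives the upper bound, and the claim follows for small $\theta_0$.

Applying the claim $2n+4$ times proves (2.5) for $j+1$.

**Step 3: conclusion.** By (2.4) and (2.7), the $g_j$ converge to some $g$, and $|g-g_j|\le C\varepsilon\theta_j$. Combining this with (2.3) for $\theta_j\asymp|t-s|^{1/2}$ gives the time estimate.

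Over $D_{1/2}$, the layers $\Lambda_j$ cover $\{0<|x_n-g|\le\theta_0/2\}$. So (2.5) and (2.6) give the sign of $u$ and the gradient bound there. Outside that strip both follow from interior estimates.

Now fix $N$. By (2.4) and (2.7), $\sum_j[\phi_j]<\infty$ for $\sigma=1$. By dominated convergence, this sum is at most $C(n)\varepsilon$ for some $\sigma=\sigma_N>0$. Lemma 2, applied inductively with this weight, bounds $\|\nabla h_j\|_{\theta_j}$ uniformly in $j$. So the $g_j$ are bounded in $C^N_{x'}$, uniformly in $t$. Since $N$ is arbitrary, Theorem A follows. ∎

**Remark.** The hodograph transform $H$ of $u$ itself solves (2.2) across $y=0$. Indeed, let $\xi_j(y)$ be a cutoff equal to $1$ for $|y|\le\theta_j/3$ and to $0$ for $|y|\ge\theta_j/2$. Test the equation for $H$ in $\{y\neq0\}$ with $(1-\xi_j)\psi$ and the equation for $H_j$ with $\xi_j\psi$, and add. By (2.6), the error is $O(\theta_j+e_j/\theta_j)\to0$.

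## 3. Solutions with $\partial_tu\le M$

Let $M\ge0$. For $J=(a,b)$, the time average $u_J(x)=|J|^{-1}\int_Ju\,dt$ satisfies
$$|J|\,\Delta u_J=u^+(\cdot,b)-u^+(\cdot,a)-\int_Jf(u)\,dt .\tag{3.1}$$
This holds for a.e. endpoints, and for all endpoints after Lemma 5. In particular $\Delta u_J$ is locally bounded for every $J$, so $u_J$ is continuous.

Since $u-Mt$ is nonincreasing in $t$, we can define at every point
$$u(x,t)=\lim_{\tau\downarrow0}u_{(t-\tau,t)}(x),\qquad u_*(x,t)=\lim_{\tau\downarrow0}u_{(t,t+\tau)}(x).$$
Then
$$u_{(t,t+\tau)}-M\tau\le u_*(\cdot,t)\le u(\cdot,t)\le u_{(t-\tau,t)}+M\tau .\tag{3.2}$$
The function $u$ is upper semicontinuous and left-continuous in $t$. The function $u_*$ is lower semicontinuous, and $u=u_*$ a.e.

**Lemma 3 (compactness).** *Let $u_k$ be solutions in $B\times I$ with sources $f_k$. Suppose that $u_k$, $\partial_tu_k$ and $|f_k(u_k)|$ are uniformly bounded above, and that $f_k$ tends to a constant $-c$ in $C^\infty_{\rm loc}$ of each closed half-line. Along a subsequence there are $t^*\in\bar I$ and a solution $U$ in $\{t<t^*\}$, with source $-c$, such that:*

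- *$u_k\to-\infty$ locally uniformly in $\{t>t^*\}$;*
- *in $\{t<t^*\}$ the time averages converge locally uniformly, and whenever $z_k\to z$,*
$$U_*(z)\le\liminf u_k(z_k)\le\limsup u_k(z_k)\le U(z).\tag{3.3}$$

*Proof.* By (3.1) and Harnack's inequality we can pass to a subsequence along which, for each rational $J$, $(u_k)_J$ converges locally uniformly to a finite function or to $-\infty$. Let $t^*$ be the supremum of the right endpoints of the intervals of the first kind, or $\inf I$ if there are none. The convergence statements follow from (3.2), and they imply a.e. convergence in $\{t<t^*\}$. Caccioppoli's inequality shows that $U$ is a solution. ∎

**Lemma 4 (rigidity).** *Let $U$ be a solution in $B\times J$ with source $-c$ and $\partial_tU\le0$. If $U(x_0,\cdot)$ is constant on $J$ for one point $x_0$, then $U$ is stationary in $B\times J$.*

*Proof.* Since $\partial_tU\le\partial_tU^+\le0$, we have $\Delta U\le c$ and $\partial_tU-\Delta U\le-c$. The continuous function $V(x,t)=U_{(t-\tau,t)}(x)$ satisfies the same inequalities. So $V(x,t_1)-V(x,t)$ is nonnegative and supercaloric for $t>t_1$. It vanishes at $x_0$, hence identically. Let $\tau\to0$. ∎

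The next lemma is a version of [DG].

**Lemma 5.** *$u^+$ is continuous.*

*Proof.* It suffices to show that $u(z_0)=a>0$ implies $u_*(z_0)=a$. Let $U$ be a limit of $u(x_0+rx,t_0+r^2t)$ as $r\to0$. It is a bounded entire solution with zero source, $\partial_tU\le0$ and $U\le a$. Moreover $U(0,t)=a$ for $t<0$, and $U(0,t)=u_*(z_0)$ for $t>0$.

By Lemma 4 and the maximum principle, $U=a$ for $t<0$. Also $\partial_t(a-U^+)=\Delta(a-U)$ and $0\le a-U\le C(a-U^+)$. Testing with $e^{-\sqrt{1+|x|^2}}$ and using Gronwall's lemma gives $U\equiv a$. ∎

Consequently both phases are open and $\Gamma$ is closed. In Lemma 3, $u_k^+\to U^+$ locally uniformly, and $u_k\to U$ smoothly in $\{U>0\}$.

We can now define $\mathcal R$ precisely. A point $z\in\Gamma$ is *regular* if it lies in some $Q^-_{r/2}(z_1)$ with the following property. For some $a>0$ and after a rotation, $a^{-1}u(x_1+rx,t_1+r^2t)$ and its source satisfy the hypothesis of Theorem A, with $\varepsilon<\varepsilon_*$, on a neighborhood of $\overline{Q_1^-}$. This condition is stable under (3.3), so in Lemma 3
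$$z_k\in\Sigma(u_k),\quad z_k\to z\quad\Longrightarrow\quad z\in\Sigma(U)\cup\{t=t^*\}.\tag{3.4}$$
If $U$ is smooth, every zero with $\nabla U\neq0$ is regular.

**Lemma 6 (strong maximum principle for $\partial_tu$).** *Let $\partial_tu\le M$ in $O\times J$, where $O$ is connected. Let $f$ have Lipschitz constant $L\le L_0$ on the range of $u$, and let $B'\Subset O$ be a ball.*

1. *If $\partial_tu\le M-\eta$ in $B'\times J$, then $\partial_tu\le M-\kappa\eta+CLM$ near any compact subset of $O\times J$. The constants $\kappa,C>0$ depend only on the sets and on $L_0$.*
2. *If $LM=0$ and $\partial_tu=M$ in $B'\times J$, then $\partial_tu=M$ in $O\times J$.*

*Proof.* Put
$$Y=M-\tau^{-2}\int_t^{t+\tau}\big(u(x,s)-u(x,s-\tau)\big)\,ds\ \ge0 .$$
By (3.1), $Y_t$ and $\Delta Y$ are locally bounded. Convexity gives
$$u^+(t+\tau)-2u^+(t)+u^+(t-\tau)\ge1_{\{u(t)>0\}}\big(u(t+\tau)-2u(t)+u(t-\tau)\big).$$
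Also $|u(s)-u(s-\tau)|\le2M\tau-(u(s)-u(s-\tau))$. Hence (3.1) yields
$$1_{\{u>0\}}Y_t-\Delta Y+LY\ge-LM .$$

Shrink $O$ to a smooth connected subdomain of some $B_R$, shrink $J$ slightly, and suppose that $Y\ge\eta$ on $B'\times J$. Let $\psi$ solve $\psi_t-\Delta\psi+L_0\psi=0$ in $(O\setminus \bar B')\times J$, with zero data initially and on $\partial O$. On $\partial B'$ let its data increase smoothly from $0$ to $\eta$. Then $\psi>0$ and $\psi_t\ge0$, so $\psi$ is a subsolution of the degenerate operator above. The maximum principle gives
$$Y+LM(R^2-|x|^2)\ge\psi .$$
To justify this step, add $\epsilon\,\partial_t$ to the operator and use the maximum principle for $W^{2,1}_{n+1}$ functions. The time derivatives are bounded, so the error is absorbed by $C\epsilon(R^2-|x|^2)$. Then let $\epsilon\to0$.

Letting $\tau\to0$ proves (1). For (2), suppose $Y>0$ at some point. Then $Y\ge\eta>0$ on a small cylinder around that point. The same comparison gives $Y>0$ somewhere in $B'\times J$, a contradiction. ∎

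## 4. Proof of Theorem B

We adapt Federer's blow-up argument. We have no doubling estimate, so we weight the Hausdorff sums by the size of the solution.

Fix $s>n$ and $\gamma>0$. For a set $S$ of diameter $r$ put
$$A(S)=|f(0)|r^2+\sup\{u^+(z):d(z,S)<4r\},\qquad\zeta(S)=r^sA(S)^\gamma .$$
Call $E$ *negligible* if, for every $\epsilon>0$, it has a countable cover by sets of diameter less than $\epsilon$ with $\sum\zeta<\epsilon$. Countable unions of negligible sets are negligible. So are $\mathcal P^s$-null sets, and in particular time slices. If $f(0)\ne0$, negligible sets are $\mathcal P^{s+2\gamma}$-null.

Call a set $S$ of diameter $r>0$ *heavy* if it has no cover by sets of diameter at most $r/2$ with $\sum\zeta\le\zeta(S)/2$.

**Lemma 7.** *Assume that $f(0)<0$ and $\partial_tu\le M$, or that $f$ is constant and $\partial_tu\le0$.*

1. *If $E$ is not negligible, some $z\in E$ lies in heavy subsets of $E$ of arbitrarily small diameter.*
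2. *Let $S_k\subset\Sigma$ be heavy sets in a fixed compact set, with diameters $r_k\to0$, and let $z_k\in S_k$. Along a subsequence, the functions $u_k=u(x_k+r_kx,t_k+r_k^2t)/A(S_k)$ converge in $Q_4$ to some $U$ as in Lemma 3, and the rescaled sets $\tilde S_k$ have a Hausdorff limit. The part $K$ of that limit in $\{t<t^*\}$ is a non-negligible subset of $\Sigma(U)$.*

*Proof.* (1) Let $E_j$ consist of the points of $E$ that lie in no heavy subset of $E$ of diameter less than $1/j$. Every small subset of $E_j$ can be covered by subsets of itself with half the diameter and half the total cost. Iterating shows that $E_j$ is negligible. So $E\neq\bigcup E_j$.

(2) Heaviness gives $A(S_k)>0$. We have $u_k\le1$ and $f_k(v)=r_k^2f(A(S_k)v)/A(S_k)$, so Lemma 3 applies. By (3.4), $K\subset\Sigma(U)$.

Suppose $K$ is negligible. Cover it by small open sets, with the relevant neighborhoods compactly contained in $\{t<t^*\}$ and with $\sum\zeta_U<1/8$. Cover $\overline{Q_1}\cap\{t=t^*\}$ by small open sets with $\sum(\operatorname{diam})^s<2^{-\gamma}/8$. Finitely many of these sets cover $\tilde S_k$ for large $k$. Since $u_k^+\to U^+$, their total cost for $u_k$ is less than $1/2$. But $\zeta_{u_k}(\tilde S_k)=1$ and heaviness is scale invariant, a contradiction. ∎

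We consider two cases:

- $s>n+1$ and $E=\Sigma$;
- $s>n$ and $E=\{z\in\Sigma:\operatorname{dev}(z,r)\ge\eta\text{ for all }r<\eta\}$, for some $\eta>0$.

We may intersect $E$ with a compact set. Since $s,\gamma,\eta$ are arbitrary, Theorem B follows from (1.2) once $E$ is shown to be negligible in both cases. Suppose it is not.

In the second case, the lower bound on $\operatorname{dev}$ survives the blow-up of Lemma 7 whenever the limit source is nonzero. Indeed, if $\operatorname{dev}_U(z,2r)<\eta/8$ and $\tilde z_k\to z$, then (3.3) gives $\operatorname{dev}_{u_k}(\tilde z_k,r)<\eta$ for large $k$.

**Step 1: a monotone blow-up.** Let $m(z)$ be the infimum of the constants $M\ge0$ such that $\partial_tu\le M$ near $z$. By repeated bisection there are $m_0\ge0$ and non-negligible sets $E_k\subset E$ on which $|m-m_0|\le1/k$. Choose heavy sets $S_k\subset E_k$ containing points $z_k$, so small that $\partial_tu\le m_0+2/k$ in $Q_{4r_k}(z_k)$.

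Let $U$ and $K$ be given by Lemma 7, and let $\lambda=\lim r_k^2/A(S_k)$. Then $U$ has source $-c=\lambda f(0)$, and $\partial_tU\le M_0:=\lambda m_0$. We claim that $M_0=0$. Suppose that $M_0>0$, so that $c>0$, and let $(x_1,t_1)\in K$.

Assume first that $U(x_+,t_1)>0$ for some $x_+\in B_4$. If $\partial_tU(x_+,t_1)<M_0$, then smooth convergence and Lemma 6(1) give $\partial_tu_k\le M_0-\kappa'$ in a fixed neighborhood of $(x_1,t_1)$, with $\kappa'>0$. This contradicts $m\to m_0$ on $S_k$. So $\partial_tU(x_+,t_1)=M_0$.

By the strong maximum principle in the positive phase and Lemma 6(2),
$$U=h(x)+M_0(t-t_1)\quad\text{in }B_4\times(t_1-\tau,t_1]$$
for some $\tau>0$. Here $h$ is continuous and $h(x_1)=0<h(x_+)$. The equation becomes $M_01_{\{h>M_0(t_1-t)\}}=\Delta h-c$. The right side does not depend on $t$, so the nonempty open set $\{0<h<M_0\tau\}$ has measure zero. This is impossible.

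Hence $U(\cdot,t_1)\le0$ in $B_4$. For $J=(t_1,t_1+\tau)$ we have $U_J\le M_0\tau$ and, by (3.1), $\Delta U_J\ge c$. The maximum principle in $B_2$ and (3.2) give, for all small $\tau$,
$$U(\cdot,t_1+\tau)\le2M_0\tau-\frac{3c}{2n}<0\quad\text{in }\bar B_1 .$$
So every time occurring in $K$ is isolated from the right among such times. Then $K$ lies in countably many time slices and is negligible, a contradiction. Thus $\partial_tU\le0$.

**Step 2: a second blow-up.** The swept volume $\mu=-\partial_t1_{\{U>0\}}$ is a Radon measure. The set where $\limsup_{r\to0}r^{-n}\mu(Q_r(z))>0$ has $\sigma$-finite $\mathcal P^n$ measure, so it is negligible. Remove it from $K$ and apply Lemma 7 at a fixed remaining point. We obtain a solution $V$ with $\partial_tV\le0$ and source $-c'\le0$, and a non-negligible set $K'\subset\Sigma(V)$.

There is no ball on which $V$ is positive at one time and negative at a later time. Such a ball would force $\mu(Q_{4r_k}(z))\gtrsim r_k^n$.

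Let $(x,t)\in K'$. Since the phases are open, $V(x,\cdot)$ must vanish on an interval with endpoint $t$. By Lemma 4, $t$ lies in the closure of one of the countably many maximal open intervals on which $V$ is stationary. The endpoints contribute a negligible set. So we may assume that $V=V(x)$ and $\Delta V=c'$.

**Step 3: stationary solutions.** If $V\equiv0$, then $c'=0$ and $\zeta\equiv0$, so $K'$ is negligible. Otherwise $K'\subset Z\times\mathbb R$, where $Z=\{V=|\nabla V|=0\}$ is a proper analytic set. Thus $\dim_pK'\le n+1$, a contradiction in the first case.

Consider the second case. If $c'=0$, then $V$ is harmonic and $\dim Z\le n-2$. If $c'>0$, the points of $Z$ where $D^2V$ has rank one are thin, so they do not occur in $K'$. At the other points of $Z$ the rank is at least two, so they lie in countably many $(n-2)$-dimensional manifolds. In either event $\dim_pK'\le n$, again a contradiction. ∎

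## 5. Proof of Theorem C

We work in a compact cylinder near which $\partial_tu\le-c_0$. For $z_0\in\Gamma$ put
$$A(r)=\sup_{Q_r^-(z_0)}u^+=\sup_{B_r(x_0)}u^+(\cdot,t_0-r^2)\ge c_0r^2 .$$
A *blow-up* at $z_0$ is a limit in $Q_1^-$ of $u(x_0+rx,t_0+r^2t)/A(r)$ along a sequence $r\to0$. The rescaled functions are nonnegative on the negative time axis, so Lemma 3 applies with $t^*=0$.

Every blow-up $U$ satisfies $U(0,t)\ge0$. It also belongs to the class $\mathcal G$ of solutions with a constant source $-c$ and with $\partial_tU\le-\kappa|c|$, where $\kappa=c_0/(1+|f(0)|)$. This class is closed under blow-ups, and its stationary members are harmonic.

**Lemma 8.** *Let $U\in\mathcal G$ be non-stationary in $B\times J$, with $U(x_+,t)>0>U(x_-,t)$ for all $t\in J$. Then $U$ has a regular point near which it is strictly decreasing in time.*

*Proof.* By Lemma 4, the smooth function $U(x_+,\cdot)$ is not constant. So it is strictly decreasing on some interval $(a,b)$. By Lemma 4 again, so is $U(x,\cdot)$ for every $x$.

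Let $T(x)\in[a,b]$ be the time at which $U(x,\cdot)$ changes sign, with $T(x_-)=a$ and $T(x_+)=b$. It is continuous because both phases are open. So there are a ball $B_R(x_1)\Subset\{a<T<b\}$ and a point $x_2$ in it with $T(x_2)>T(x_1)$. Choose a smooth $\psi$ with
$$\psi'>0,\qquad\psi(0)=0,\qquad\psi(|x_2-x_1|)<T(x_2)-T(x_1),\qquad\psi(R)>b-a .$$
Then $T(x)-\psi(|x-x_1|)$ attains its maximum over $\bar B_R(x_1)$ at an interior point $x_0\ne x_1$. With $t_0=T(x_0)$, it follows that for small $r$
$$U(\cdot,t_0-r^2)<0\quad\text{in }B_{|x_0-x_1|-Cr^2}(x_1).\tag{5.1}$$

Define $A(r)$ for $U$ at $(x_0,t_0)$. We claim that $A(r)\gtrsim r^2$. This is clear if $c\neq0$. If $c=0$, the average $W=U_{(t_0-r^2,t_0)}$ is negative and harmonic in the ball (5.1), and it is bounded away from zero at $x_1$. Hence $-W\gtrsim r$ somewhere in $B_{r/2}(x_0)$. On the other hand, in $B_r(x_0)$ we have $W\le A(r)$ and $|\Delta W|\le A(r)/r^2$, and $W(x_0)\ge0$. Harnack's inequality gives $W\ge-CA(r)$ in $B_{r/2}(x_0)$, which proves the claim.

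Therefore $A(r/2)\ge A(r)/8$ along some sequence $r\to0$, and this produces a nonzero blow-up $V$. By (5.1), $V\le0$ on a fixed half-ball at all times. So $V(0,t)\equiv0$, and $V$ is stationary and harmonic by Lemma 4. Hopf's lemma gives $\nabla V(0)\ne0$.

The rescalings of $U$ thus take both signs near $(0,-1/2)$, so they have free boundary points there. These points are regular by (3.4). ∎

Let $\mu=-\partial_t1_{\{u>0\}}$. It is Lebesgue measure in $x$, lifted to the graph $\Gamma$. Call $z\in\Sigma$ *quiet* if
$$r^{-n}\mu(\mathcal R\cap Q_r(z))\to0\qquad(r\to0).$$
The measure $\mu|_{\mathcal R}$ vanishes on $\Sigma$. By the standard density theorem, $\mathcal P^n$-a.e. point of $\Sigma$ is quiet. By (1.2), we need only treat quiet points.

**Lemma 9.** *Every blow-up $U$ at a quiet point is nonnegative, or else stationary and harmonic. In particular, $U_t-\Delta U=-c$.*

*Proof.* The conclusion of Lemma 8 cannot hold for $U$. If it did, a small ball near the regular point would pass from the positive to the negative phase. The same would hold for the rescalings of $u$, whose free boundary points there are regular by (3.4). This contradicts quietness.

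Suppose $U$ takes negative values, and let $t_-$ be the infimum of the times at which it does. For each $t\in(t_-,0)$, $U(\cdot,t)$ also takes positive values. Otherwise $U\le0=U(0,\cdot)$ from then on. Lemma 4 and the maximum principle would then give $U=0$ at those times, although negative values persist.

By Lemma 8, $U=h(x)$ for $t>t_-$, where $h$ is harmonic and changes sign. If $t_->-1$, then $U\ge0$ solves $U_t-\Delta U=-c$ before $t_-$. So $U^+(\cdot,t_-)=h^+$ is real analytic, which is false. Hence $t_-=-1$. ∎

**Lemma 10.** *At a quiet point, one of the following holds. In both cases the blow-ups extend to $\mathbb R^n\times(-\infty,0)$.*

1. *No blow-up has a singular point.*
2. *Every blow-up is a harmonic quadratic form $q$ with $\sup_{B_1}q=1$, and $A(r)=O(r^{3/2})$.*

*Proof.* We use a standard three-annulus argument. Let $\ell\in\{1,2\}$ and $N=\ell+\frac12$. For a fixed small $\sigma>0$ and all small $r$, we claim that
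$$A(\sigma r)\ge\sigma^NA(r)\quad\Longrightarrow\quad A(\sigma^2r)\ge\sigma^NA(\sigma r).\tag{5.2}$$

Otherwise some blow-up satisfies $a:=A_U(\sigma)\ge\sigma^N$ and $A_U(\sigma^2)\le\sigma^Na$. By Lemma 9 and Harnack's inequality, $\sup_{Q^-_{s/2}}|U|\le CA_U(s)$ for $s\le1$. So $U$ is smooth up to $t=0$ with uniform bounds. Its Taylor polynomial $P$ of parabolic degree $\ell$ satisfies $|U-P|\le Cs^{\ell+1}$ in $Q_s^-$ for $s\le1/4$.

For small $\sigma$ we get $\sup_{Q_\sigma^-}|P|\ge a/2$, and hence $\sup_{Q^-_{\sigma^2/2}}|P|\ge C^{-1}\sigma^\ell a$. Therefore
$$A_U(\sigma^2)\ge C^{-1}\sigma^\ell a-C\sigma^{2\ell+2}>\sigma^Na ,$$
a contradiction. This proves (5.2).

Take $N=5/2$. Since $A(r)\ge c_0r^2$, the premise of (5.2) holds at $r=\sigma^j$ for arbitrarily large $j$, and hence for all large $j$. So $A(Rr)\le CR^{5/2}A(r)$ when $R\ge1$ and $Rr$ is small. Blow-ups therefore extend to all $t<0$, with $A_U(1)=1$. By Lemma 9 and Liouville's theorem they are polynomials of parabolic degree at most $2$.

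Now take $N=3/2$. The premise of (5.2) either holds for all large $j$ or fails for all large $j$. If it holds, all blow-ups are nonzero affine functions of $x$, and we are in case (1).

If it fails, then $A(sr)\le Cs^{3/2}A(r)$ for $s\le1$. So each blow-up has the form $q(x)-\beta t$, with $q$ a quadratic form. By Lemma 9, either $\beta=0$ and $q$ is harmonic, or $\beta>0$ and $q\ge0$. The two classes are closed and disjoint in the set of blow-ups, since one consists of harmonic forms and the other of nonnegative functions. That set is connected, because it is the limit set of a continuous precompact curve in $L^1_{\rm loc}$. So only one class occurs. The first gives case (2). In the second, $U>0$ for $t<0$, which gives case (1). ∎

We finish with a consequence of Fatou's lemma. Suppose that, along a sequence $s\to0$, a set $F$ is covered by $N_s$ cylinders of radius $s$ and duration $\tau_s$. Then
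$$\int^*\mathcal H^{n-2}(F_t)\,dt\le C\liminf N_s\,s^{n-2}\tau_s .\tag{5.3}$$

**Points of type (1).** Fix $\epsilon>0$ and such a point $(x,t)$. All singular points $(x',t')$ with $x'$ close to $x$ satisfy
$$t'\ge t-\epsilon|x'-x|^2 .\tag{5.4}$$
Indeed, $t'\to t$ as $x'\to x$, because $\Gamma$ is a closed graph. If (5.4) failed along a sequence, then by (3.4) the blow-up at the scales $\sqrt{t-t'}$ would have a singular point at time $-1$.

Let $F^j$ be the set of points of type (1) for which (5.4) holds whenever $|x'-x|<1/j$. Nearby points of $F^j$ satisfy $|t-t'|\le\epsilon|x-x'|^2$. Apply (5.3) with $N_s\le Cs^{-n}$ and $\tau_s\le C\epsilon s^2$. The integral for $F^j$ is at most $C\epsilon$. Let $j\to\infty$ and then $\epsilon\to0$.

**Points of type (2).** We use the ordering of nearby blow-ups, an idea from [FRS]. Fix a small $\eta>0$. These points form a countable union of sets $F$ with the following property. There are $r_0$ and $C_0$ such that, for all $z\in F$ and $r<r_0$, we have $A(r)\le C_0r^{3/2}$ and
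$$|u(x+ry,t-r^2)/A(r)-q_{z,r}(y)|\le\eta\qquad(|y|\le1/\eta)$$
for some normalized harmonic quadratic form $q_{z,r}$.

Let $z,z'\in F$, and suppose $e=(x'-x)/r$ has $|e|\le1$. We claim that $|D^2q_{z,r}\,e|\to0$ uniformly as $\eta\to0$. The functions $u(\cdot,t-r^2)$ and $u(\cdot,t'-r^2)$ are ordered. In a limit of counterexamples, a harmonic function
$$aq(y)-(1-a)q'(y-e),\qquad a\in[0,1],$$
would therefore have one sign on $\mathbb R^n$, and so be constant. This forces $a=1/2$, $q=q'$ and $D^2q\,e=0$, which proves the claim.

The trace-free matrix $D^2q_{z,r}$ has two eigenvalues bounded away from zero. So, given $\epsilon$, we can choose $\eta$ such that inside $B_r(x)$ the spatial projection of $F$ lies within $\epsilon r$ of an $(n-2)$-plane. That part of the projection is covered by $C\epsilon^{2-n}\le\epsilon^{1-n}$ balls of radius $\epsilon r$ centered on it, if $\epsilon=\epsilon(n)$ is small. Iterating gives $N_s\le Cs^{1-n}$.

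For nearby points of $F$ with $t'>t$, we also have
$$c_0(t'-t)\le u(x',t)\le A(2|x'-x|)\le C|x'-x|^{3/2}.$$
So $\tau_s\le Cs^{3/2}$, and the right side of (5.3) is zero. This proves Theorem C. ∎

## 6. Proof of Theorem D

### 6.1. The upper bound on $\partial_tu$

We prove an estimate of Aronson–Bénilan and Li–Yau type for (1.1), uniformly in $m$. Put
$$P=p_m+\nu\log\rho_m,\qquad q=P_t-|\nabla P|^2,\qquad b=\frac1{(m-1)p_m+\nu},\qquad g=G(p_m).$$
As functions of $P$, these satisfy $b'=-(m-1)(1-\nu b)b^2\le0$ and $g'\le0$.

Equation (1.1) reads $bq=\Delta P+g$. Applying $\partial_t-2\nabla P\cdot\nabla$ gives
$$b(q_t-2\nabla P\cdot\nabla q)=\Delta q+2|D^2P|^2+(g'-b'q)(q-|\nabla P|^2).$$

Fix $0<t_1<t_2$, and choose $O\Subset\Omega$ containing $\{\rho=1\}$ for $t\le t_2$. The strong maximum principle in $\{\rho<1\}$ shows that $\rho>0$ for $t>0$. By uniform convergence, $\rho_m$ stays in a compact subset of $(0,1)$ near $\partial O\times[t_1,t_2]$ for large $m$. Interior estimates then bound $q$ there, uniformly in $m$.

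Let $s=t-t_1$. At a negative minimum of $sq$ away from the parabolic boundary of $O\times[t_1,t_2]$,
$$\frac{b|q|}s\ge\frac2n(bq-g)^2+(m-1)(1-\nu b)b^2q^2 .$$
If $\nu b\le1/2$, the last term gives $s|q|\le2p_m+2\nu/(m-1)$. If $\nu b>1/2$, the first term gives $|q|\le4\nu|g|$ or $s|q|\le4n\nu$. The $p_m$ are uniformly bounded, so $q\ge-C/s$. Hence
$$\partial_tu_m=-\rho_mP_t\le-\rho_mq\le C/s .$$
Letting $m\to\infty$ proves (1).

### 6.2. Growing tumors

If $\partial_tu$ vanished at a point of $\{u>0\}$, then the strong maximum principle and Lemma 6(2) would make $u$ stationary on a time interval. So $\partial_tu<0$ in the positive phase, which is nonempty at every time. Lemma 6(1) with $M=0$ gives $\partial_tu\le-c_0$ locally, and Theorem C applies.

The set of times with $\Sigma_t\ne\emptyset$ is closed in $(0,\infty)$, and for $n=2$ it has measure zero. It remains to prove smoothness in time on an open interval without singular points.

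On such an interval, $\Gamma_t$ is a compact smooth hypersurface. The function $u(\cdot,t)$ solves $-\Delta u=f(u)$ in $\{u<0\}$ with zero boundary values. Since $f'<0$ there, this solution is unique. By Schauder theory and the implicit function theorem, it depends smoothly on the domain.

Suppose the local graphs $g$ are $C^\beta$ in time. By Theorem A this holds for $\beta=1/2$. Interpolating with the spatial bounds shows that $t\mapsto g(\cdot,t)\in C^k$ is of class $C^{\beta'}$ for all $k$ and all $\beta'<\beta$. Hence the flux from the elliptic side,
$$a=\sqrt{1+|\nabla'g|^2}\,|\nabla u^-|,$$
lies in the parabolic Hölder space $C^{2\beta',\beta'}$.

By the Remark in §2, the hodograph transform solves the uniformly parabolic conormal problem
$$H_t=\operatorname{div}\mathcal A(\nabla H)-f(y)H_y\quad(y>0),\qquad\mathcal A_n(\nabla H)=-a\quad(y=0).$$
Weak solutions of such problems with bounded gradient and Hölder data have Hölder gradient up to the boundary [L]. Schauder estimates then give $H\in C^{2\beta'+1,\beta'+1/2}$ whenever $2\beta'\notin\mathbb N$. So $g$ is $C^{\beta'+1/2}$ in time. Iterating gives smoothness of $g$, and of $u$ on each side. This proves (2).

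### 6.3. The modulus of continuity

Center at a point where $u\le0$, and rescale so that $|u|\le1$, $|f(u)|\le1$ and $\partial_tu\le1$ in $Q_1$. Let $c_n$ be small and $K=K(n)$ large.

*Claim. If $u\le a\le1$ in $Q_r$ and $r\le e^{-K/a}$, then $u\le a-e^{-K/a}$ in $Q_{s/2}$, where $s=c_n\sqrt a\,r$.*

First, $u(x_1,-s^2)<a/2$ for some $x_1\in B_{r/2}$. Suppose not, and let $J=(-s^2,10s^2)$. Since $u(0,0)\le0$, we have $u_J(0)\le a/10$. On $O=B_{r/2}\cap\{u_J<a/8\}$, (3.2) gives $u(\cdot,10s^2)\le a/4$, and then (3.1) gives $\Delta u_J\le-a/(50s^2)$. So
$$u_J+\frac{a|x|^2}{100ns^2}$$
is superharmonic in $O$. For small $c_n$ it is at least $a/8$ on $\partial O$, which contradicts its value at $0$.

Now apply Harnack's inequality to $a-u_{(-s^2,-s^2/2)}$, whose Laplacian is $O(a/s^2)$. With (3.2) this gives $a-u(\cdot,-s^2/2)\ge ca$ on $B_{cs}(x_1)$. The nonnegative function $a-u$ satisfies $(\partial_t-\Delta)(a-u)\ge-2$. The Gaussian lower bound for the Dirichlet heat kernel of $B_r$ yields
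$$a-u\ge ca\,e^{-Cr^2/s^2}-2s^2\ge e^{-K/a}\quad\text{in }Q_{s/2}.$$
This proves the claim.

Given $\alpha\in(0,1)$, start from $a=1$ and $r=e^{-K/\alpha}$. After at most $1+e^{K/\alpha}$ applications of the claim, we have $u\le\alpha$ on a cylinder of radius at least $\exp(-e^{C/\alpha})$. Thus $\sup_{Q_r}u^+\le C/\log\log(1/r)$ for small $r$.

Take two points at distance $d$. If one is within $\sqrt d$ of $\{u\le0\}$, use this bound. Otherwise interior estimates bound the difference of their values by $C\sqrt d$. This proves (3).

### 6.4. Optimality for $n\ge3$

Take $\Omega=B_4$, $\rho_L=0$ and $\rho_{m,0}=\rho_0$. Let $\rho_0$ be radial, increasing for $|x|\le1$, equal to $1$ for $1\le|x|\le3$, and decreasing for $|x|\ge3$.

By [KPS, §4], interior points of $\{\rho_0=1\}$ stay in the negative phase for a short time. So $u<0$ on $\partial B_2\times(0,t_2)$ for some $t_2>0$. By comparison, raising $\rho_0$ in $B_1$ only lowers $u$.

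By Sturm's theorem on sign changes, $\rho_m(\cdot,t)$ remains unimodal in $|x|$. Hence $u^+(\cdot,t)$ is radially nonincreasing in $B_2$ for $t<t_2$.

Note that $f(u)\le0$. If $u(0,\cdot)>0$ on $J=(a,b)$, then (3.1) and Green's formula give
$$-u_J|_{\partial B_2}\le\frac C{|J|}\int_{B_2}u^+(x,a)\,|x|^{2-n}dx .\tag{6.1}$$
By the maximum principle, $u^+\le\nu\sup_{B_1}(1-\rho_0)$ in $B_2$ for $t<t_2$. Choose $\rho_0$ so close to $1$ in $B_1$ that (6.1) fails for $J=(t_2/3,t_2/2)$. Then $u(0,\cdot)$ first vanishes at some time $t_0\in(0,t_2)$. Shift $t_0$ to $0$.

Write $\alpha(\tau)=u(0,-\tau)$ and $\{u(\cdot,-\tau)>0\}\cap B_2=B_{R(\tau)}$. For small $\tau$, (6.1) with $J=(-\tau,0)$ gives
$$c\tau\le\int_{B_{R(\tau)}}u(x,-\tau)|x|^{2-n}dx\le C\alpha(\tau)R(\tau)^2 .\tag{6.2}$$

Suppose that $\alpha(\tau)\log\log(1/\tau)\to0$. Then $R(\tau)^2/(\tau\log\log(1/\tau))\to\infty$. Let $X$ be Brownian motion with generator $\Delta$, started at $0$. By the law of the iterated logarithm, the exit time
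$$\varsigma=\inf\{\tau>0:|X_\tau|\ge R(\tau)\}$$
is almost surely positive. Since $u^+$ is continuous and vanishes at the origin, Itô's formula gives
$$\mathbb E\big[u(X_\tau,-\tau);\ \varsigma>\tau\big]\le G(0)\tau .$$
For small $\tau$, the event $\{\varsigma>\tau,\ |X_\tau|\le\sqrt\tau\}$ has probability bounded below. By radial monotonicity, $u(x,-\tau)\le C\tau$ for $\sqrt\tau\le|x|\le R(\tau)$. The first inequality in (6.2) now gives $c\le C\alpha(\tau)+CR(\tau)^2$. So $R(\tau)\ge R_0>0$ for all small $\tau$.

Thus $u$ solves a linear heat equation in $B_{R_0}$ up to time $0$. In the half-ball $\{x_1>0\}$, the derivative $-\partial_1u$ is nonnegative. It is not identically zero, because $u(\cdot,-\tau)$ is analytic and nonconstant in $B_{R(\tau)}$. By the strong maximum principle it is positive at time $0$. But radial monotonicity gives $u^+(\cdot,0)\equiv0$ in $B_2$. This contradiction completes the proof of Theorem D. ∎
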